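# Root-N Estimation under Normal Measurement Error Is Governed by the Meromorphic Growth of the Regression Function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a parametric regression whose covariate has an unspecified distribution and is observed with normal error of known variance. Root-N estimators exist for particular regression functions, but the class for which they exist has not been determined. I show that the answer depends on the growth of the regression function in the complex plane. A link permits root-N estimation at every noise level if and only if it is meromorphic with Nevanlinna characteristic $o(r^2)$. It permits it at some noise level if and only if the characteristic is $O(r^2)$. For bounded covariates, the noise level at which the information vanishes is found for every regression function. The complementary log-log and Cauchy links have zero information at all noise levels. Probit regression has a phase transition: with slope $\beta$ and error variance $\sigma^2$, the critical value of $\beta^2\sigma^2$ rises from $\sqrt2$ for heavy-tailed covariates to $2$ for bounded ones. The estimators never estimate the covariate distribution.

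## 1 Introduction

Exposures such as blood pressure and nutrient intake are recorded with error, and ignoring the error biases a fitted regression (Carroll et al., 2006). A correction based on a parametric law for the true covariate is fragile, because that covariate is never seen. One would rather leave its law unspecified. When can the regression parameter then still be estimated at the rate $N^{-1/2}$?

For normal error, there are positive answers in special cases. Conditional scores handle canonical generalized linear models (Stefanski and Carroll, 1987). Corrected scores handle suitable entire functions (Stefanski, 1989; Nakamura, 1990). Stefanski also showed that a given score can be corrected only if it is entire in the covariate. This does not exclude other estimating functions, as logistic regression shows.

Two lines of work treat general regression functions. Taupin (2001) and Butucea and Taupin (2008) obtained consistent estimators by deconvolution. Their rates are parametric under sufficient smoothness conditions and slower otherwise, which leaves open whether the loss is due to the method or to the problem. Tsiatis and Ma (2004) and Garcia and Ma (2017) obtained estimators by semiparametric projection. These are root-N consistent provided that the projected score is nondegenerate. I am not aware of an earlier characterization of the regression functions for which it is.

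This paper gives such a characterization. It supplies an impossibility theorem that covers all estimators, and a root-N estimator on the other side of the boundary. It also locates the boundary for probit regression, where both outcomes occur.

The key idea resembles a robustness property in Shetty, Ma and Zhao (2021), who studied nonignorable missing outcomes. Their unknown function enters the mean of the score only as a multiplier of a term that is zero by construction. A score built for one value of the nuisance is therefore exactly unbiased for every value. Tsiatis and Ma (2004) had found the corresponding robustness under measurement error. I use this robustness as a constraint. A valid score must be unbiased wherever the covariate is placed, and the resulting identity persists at complex values of the covariate. This forces the regression function to be a ratio of entire functions of limited growth. Conversely, such a ratio yields estimating functions that need no estimate of the nuisance.

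Chamberlain (2010) and Davezies, D'Haultfœuille and Mugnier (2023) study the analogous question for panel data by different methods. All proofs are in the Supplementary Material.

## 2 Semiparametric Measurement Error Model

The data are $N$ independent copies of $(Y,W)$, where
$$
E(Y\mid X)=m(X,\theta),\qquad W=X+\sigma U. \tag{1}
$$
Here $U$ is standard normal and independent of $(X,Y)$, $\sigma>0$ is known, and $\theta\in\Theta\subset\mathbb R^d$. The covariate takes values in a nondegenerate closed interval $I$, possibly $\mathbb R$.

Let $Q$ be the law of $(X,Y)$ and $G$ the law of $X$. The model consists of all pairs $(\theta,Q)$ that satisfy (1) and $E(Y^2)<K$, for a fixed $K$. If the response is binary, $Q$ is restricted accordingly and $G$ is the only nuisance.

The truth is $(\theta_0,Q_0)$, with covariate law $G_0$. Write $m_0=m(\cdot,\theta_0)$, $\dot m=\partial m/\partial\theta$, $\dot m_0=\dot m(\cdot,\theta_0)$ and $\epsilon=Y-m_0(X)$. The letter $C$ denotes a finite constant that may change between uses. The following conditions hold throughout.

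**C1.** $\Theta$ is compact and convex, with $\theta_0$ in its interior. The function $m$ is continuous in $x$ and continuously differentiable in $\theta$, with $\|\dot m(x,\theta)\|\le Ce^{C|x|}$.

**C2.** $G_0$ has no atoms and has support $I$. The equality $m(X,\theta)=m_0(X)$ holds almost surely only for $\theta=\theta_0$, and $v^{\rm T}\dot m_0(X)=0$ holds almost surely only for $v=0$.

**C3.** Under $Q_0$, $Y$ given $X=x$ has a strictly positive density $f(y\mid x)$ with respect to a $\sigma$-finite measure $\nu$ that is not concentrated at one point. The model contains a family $(\theta,Q_\theta)$ through the truth, with covariate law $G_0$, that is differentiable in quadratic mean at $\theta_0$. Its score $\dot\ell$ satisfies $E(\epsilon\dot\ell\mid X)=\dot m_0(X)$.

Conditions C2 and C3 ask that the regression be regular when $X$ is observed.

Let $\mathcal U_\delta$ consist of the members of the model with $\|\theta-\theta_0\|\le\delta$ and $|dG/dG_0-1|\le\delta$. Call $\theta$ **root-N estimable** at the truth if, for some $\delta>0$ and some estimators $\hat\theta$,
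$$
\lim_{M\to\infty}\limsup_{N\to\infty}\ \sup_{\mathcal U_\delta}\operatorname{pr}\{N^{1/2}\|\hat\theta-\theta\|>M\}=0. \tag{2}
$$
Local uniformity excludes artifacts such as $\hat\theta\equiv\theta_0$. Regularity and asymptotic linearity are not required.

Butucea and Taupin (2008) multiply a least squares criterion by a weight that makes it smooth enough to deconvolve. The denominator $B$ below plays a similar part. It will turn out that a suitable weight must exist if any method is to attain (2).

## 3 Geometric Structure of the Model

### 3.1 Likelihood and identifiability

With $\phi_\sigma$ the $N(0,\sigma^2)$ density, one observation has density
$$
p(y,w)=\int\phi_\sigma(w-x)f(y\mid x)\,dG_0(x).
$$
The normal characteristic function has no zeros, so $p$ determines $Q_0$. By C2 it determines $\theta_0$. The parameter is therefore identified even in the cases where its information is zero.

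### 3.2 Nuisance tangent space $\Lambda$ and its complement $\Lambda^\perp$

Let $\mathcal H$ be the space of square integrable functions of $(Y,W)$ with mean zero. Suppose that $h(X,Y)$ is bounded, $E(h)=0$ and $E(h\epsilon\mid X)=0$. For small $t$, the law $(1+th)\,dQ_0$ belongs to the model with parameter $\theta_0$. Its observed score is $E(h\mid Y,W)$. Let $\Lambda$ be the closure of these scores in $\mathcal H$.

For a function $\psi(y,w)$, define
$$
\Psi(z,y)=\int\psi(y,w)\phi_\sigma(w-z)\,dw .
$$
For real $z$ this is the mean of $\psi$ given $X=z$ and $Y=y$. The integral also makes sense for complex $z=\xi+i\eta$.

**Lemma 1.**

(i) A square integrable $\psi$ belongs to $\Lambda^\perp$ if and only if, for some function $B$,
$$
\Psi(X,Y)=B(X)\{Y-m_0(X)\}\quad\text{almost surely}. \tag{3}
$$

(ii) Fix $y$ with $\int\psi^2(y,w)p(y,w)\,dw<\infty$. Suppose that $p(y,w)\ge c\exp\{-\lambda w^2/(2\sigma^2)\}$ for some $c>0$ and $0<\lambda<2$. Then $\Psi(\cdot,y)$ is entire and
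$$
|\Psi(\xi+i\eta,y)|\le C\exp\left\{\frac1{2\sigma^2}\left(\frac{\lambda}{2-\lambda}\xi^2+\eta^2\right)\right\}. \tag{4}
$$
It vanishes identically only if $\psi(y,\cdot)=0$ almost everywhere.

Part (i) is the type of description given by Tsiatis and Ma (2004) and Garcia and Ma (2017). Apart from its support, the true nuisance matters only through square integrability. Part (ii) is a weighted form of the growth bound of Bargmann (1961).

### 3.3 Efficient score and growth index

The score for $\theta$ is $S_\theta=E(\dot\ell\mid Y,W)$. The efficient score $S_{\rm eff}$ is its projection on $\Lambda^\perp$, and the information is $E(S_{\rm eff}S_{\rm eff}^{\rm T})$.

Lemma 1 suggests a definition. For a continuous real function $F$ on an interval, let the **growth index** $\gamma(F)$ be the infimum of the $L>0$ for which there are entire functions $A$ and $B\not\equiv0$ with
$$
A=FB\ \text{ on the interval},\qquad |A(z)|+|B(z)|\le Ce^{L|z|^2}\ \text{ on }\mathbb C. \tag{5}
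$$
Set $\gamma(F)=\infty$ if there is no such $L$.

The functions can be taken real on $\mathbb R$. To arrange this, scale them so that $B(x_0)=1$ at a real point. Then replace $B(z)$ by $\{B(z)+\overline{B(\bar z)}\}/2$, and likewise $A$.

If $F$ extends meromorphically to $\mathbb C$, let $T(r,F)$ be the Nevanlinna characteristic of the extension (Hayman, 1964). This is the average of $\log^+|F|$ over $|z|=r$ plus the integrated count of poles in $|z|\le r$. Put $\kappa(F)=\limsup_{r\to\infty}T(r,F)/r^2$, and $\kappa(F)=\infty$ if there is no extension.

**Lemma 2.** $\kappa(F)\le\gamma(F)\le250\,\kappa(F)$.

Quotient representations of this kind are classical; see Miles (1972). A direct proof is included, and the constant is not optimized.

## 4 Main Result and Proposed Method for $\theta$

**Main Theorem.** Let $\gamma=\gamma(m_0)$.

(a) If $\sigma^2\gamma>1/2$, then $\Lambda^\perp=\{0\}$ and the information is zero. Moreover, for all estimators $\hat\theta$ and all $\delta,M>0$,
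$$
\liminf_{N\to\infty}\ \sup_{\mathcal U_\delta}\operatorname{pr}\{N^{1/2}\|\hat\theta-\theta\|>M\}\ge\tfrac12 . \tag{6}
$$

(b) If $\sigma^2\gamma<1/4$, or if $I$ is bounded and $\sigma^2\gamma<1/2$, then the information is nonsingular.

For a bounded covariate the critical error variance is thus exactly $1/(2\gamma)$. Part (a) also applies to a working law that satisfies C2 and C3. The efficient score computed under that law is then identically zero.

To construct an estimator, start from functions $\psi_\theta(y,w)$ whose transforms satisfy
$$
\Psi_\theta(x,y)=B_\theta(x)\{y-m(x,\theta)\},\qquad x\in I. \tag{7}
$$
For $|t|\le1$, put
$$
\psi_{\theta,t}(y,w)=e^{tw-\sigma^2t^2/2}\,\psi_\theta(y,w-\sigma^2t).
$$
Completing the square shows that the transform of $\psi_{\theta,t}$ is $e^{tx}\Psi_\theta(x,y)$. So $\psi_{\theta,t}$, when integrable, is unbiased at the true parameter whatever the nuisance.

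Form $2d+1$ disjoint blocks of $\lfloor N/(2d+1)\rfloor$ observations. Let $D_j(\theta)$ be the $L^2[-1,1]$ norm, in $t$, of the average of $\psi_{\theta,t}$ over block $j$. Define
$$
\hat\theta\in\mathop{\rm argmin}_{\theta\in\Theta\cap N^{-1/2}\mathbb Z^d}\ \operatorname{median}_j D_j(\theta). \tag{8}
$$
The exponential weights follow Bierens (1990). The grid is Le Cam's device, and the blocks are the usual median-of-means device. Together they remove any need for $\psi_\theta$ to be smooth in $\theta$. The requirements are as follows.

**E1.** Equation (7) holds. The $B_\theta$ are entire, real on $\mathbb R$, and bounded on compact sets uniformly in $\theta$. For some $x_0$, $\inf_\theta|B_\theta(x_0)|>0$.

**E2.** $e^{|x|}|B_\theta(x)|\,\|\dot m(x,\theta')\|$ is bounded over $x\in I$ and $\theta,\theta'\in\Theta$.

**E3.** For some $\delta>0$, $E(\psi_{\theta,t}^2)$ is bounded over $\theta\in\Theta$, $|t|\le1$ and the laws in $\mathcal U_\delta$.

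**Theorem 1.** Under E1–E3, there are $\delta>0$ and $C$ such that, for all large $N$ and all $M\ge1$, the estimator (8) satisfies
$$
\sup_{\mathcal U_\delta}\operatorname{pr}\{N^{1/2}\|\hat\theta-\theta\|>M\}\le C/M^2 .
$$

It remains to find $\psi_\theta$. Suppose that $m(\cdot,\theta)$ has a representation (5) that is real on $\mathbb R$. If $I$ is bounded and $\sigma^2L<1/2$, put $c=0$. Otherwise assume $\sigma^2L<1/4$ and choose $L<c<1/(2\sigma^2)-L$. With $Z=w+i\sigma U'$ and $U'$ standard normal, set
$$
\psi_\theta(y,w)=E\left[e^{-cZ^2}\{yB(Z)-A(Z)\}\right]. \tag{9}
$$
Adding imaginary noise to undo real noise is the device of Stefanski (1989) and Novick and Stefanski (2002). The factor $e^{-cx^2}$ is a working weight for the covariate, and it need not resemble $G_0$.

**Theorem 2.** Suppose that every $m(\cdot,\theta)$, $\theta\in\Theta$, has a representation (5), with common constants $C,L$ and with $B(x_0)=1$ at a common real point. Suppose that $\sigma^2L<1/4$, or that $I$ is bounded and $\sigma^2L<1/2$. Then (9) satisfies E1–E3. The resulting estimator, which does not depend on the truth, satisfies (2) at every truth obeying C1–C3.

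For link models the uniformity in Theorem 2 is automatic, which gives a complete classification.

**Corollary 1.** Let $m(x,\theta)=F(\alpha+\beta x)$, where $F$ is continuous on $\mathbb R$, $I=\mathbb R$ and $\beta_0\ne0$.

(i) The parameter is root-N estimable for every $\sigma>0$ if and only if $F$ extends to a meromorphic function with $T(r,F)=o(r^2)$.

(ii) It is root-N estimable for some $\sigma>0$ if and only if $F$ extends to a meromorphic function with $T(r,F)=O(r^2)$.

## 5 Proposed Method for Probit Regression

Let $Y$ be binary with $m(x,\theta)=\Phi(\alpha+\beta x)$ and $\beta_0\ne0$. Put $s=\beta_0^2\sigma^2$. Describe the covariate tails by a number $\rho$ as follows.

- If $I$ is bounded, set $\rho=\infty$.
- Otherwise suppose that $I=\mathbb R$ and that $G_0$ has a density $g$ with $\log g(x)=-\rho x^2/(2\sigma^2)+o(x^2)$ as $|x|\to\infty$, where $0\le\rho<\infty$.

A normal covariate with variance $\tau^2$ has $\rho=\sigma^2/\tau^2$. Laplace, logistic and Student covariates have $\rho=0$. Define
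$$
s^*(\rho)=\tfrac12\left\{(\rho^2+8\rho+8)^{1/2}-\rho\right\},\qquad s^*(\infty)=2 .
$$
In particular, $s^*(0)=\sqrt2$.

**Theorem 3.**

(a) If $s>s^*(\rho)$, the information is zero and (6) holds.

(b) If $s<s^*(\rho)$, the information is nonsingular and $\theta$ is root-N estimable. If $s<\sqrt2$, this holds with no condition on the tails of $G_0$.

The estimating function in (b) is explicit. For a constant $\omega>0$ with $\beta^2\sigma^2\omega<1$, it is
$$
\psi_\theta(y,w)=\omega^{1/2}\exp\left\{\frac{(1-\omega)w^2}{2\sigma^2}\right\}\left[y-\Phi\left\{\frac{\alpha+\beta\omega w}{(1-\beta^2\sigma^2\omega)^{1/2}}\right\}\right]. \tag{10}
$$
The estimator is (8), computed over a fixed small ball around $\theta_0$.

The choice $\omega=1$ is the familiar probit convolution identity (compare Carroll et al., 1984; Buzas and Stefanski, 1996). It requires $s<1$. Going further takes $\omega<1$, so that the weight grows like a reciprocal normal density. The variance can still be finite, because a response that contradicts an extreme $W$ is very rare. Part (a) shows that no other construction improves on the resulting threshold.

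Comparing Theorem 3 with the Main Theorem for bounded $I$ gives $\gamma\{\Phi(\alpha+\beta\,\cdot)\}=\beta^2/4$.

## 6 Examples

The table assumes C1–C3 and nonzero slopes and amplitudes.

| Regression function | Growth index | Root-N estimable |
|---|---|---|
| Polynomial, sum of exponentials, Michaelis–Menten, logit | $0$ | For every $\sigma$ |
| Probit, binary response | $\beta^2/4$ | Yes below $s^*(\rho)$, no above it |
| Complementary log-log, Gompertz | $\infty$ | For no $\sigma>0$ |
| Cauchy link, $\log x$, $x^b$ with noninteger $b$ | $\infty$ | For no $\sigma>0$ |
| Spline with an active interior knot | $\infty$ | For no $\sigma>0$ |

The first row consists of ratios of entire functions of exponential type. The third row is built from $\exp(-e^z)$, which is entire of infinite order, so $\kappa=\infty$. Even an entire regression function can therefore have zero information at every noise level.

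The last two rows have no meromorphic extension. The derivatives of $\arctan z$ and $\log z$ have simple poles, which the derivative of a meromorphic function cannot have. The logarithmic derivative of $z^b$ has a noninteger residue. A spline with two different polynomial pieces violates the identity theorem.

## 7 Discussion

Exact robustness to a nuisance function is usually used to build estimators. Under normal measurement error it also determines when root-N estimators exist. The answer is sensitive to the link: the logit, probit and complementary log-log links fall into three different regimes.

Several matters are not settled here. The results do not cover equality at the thresholds, or the optimal rate when the information is zero. For unbounded covariates and $1/4\le\sigma^2\gamma\le1/2$, the answer can depend on the tails, and I have determined it only for probit. Outside link models, the estimator needs the uniform representation in Theorem 2. No efficiency is claimed for (8).

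For a continuous response, the negative results concern the conditional mean model (1). Further assumptions, such as normal regression errors, can supply more information. For a binary response there is no such qualification, since the mean determines the conditional law.

# Supplementary Material

One standard fact is used twice. Suppose that a signed measure $\mu$ has $\int e^{|x|}d|\mu|<\infty$ and $\int e^{tx}d\mu=0$ for almost all $|t|\le1$. Then $\mu=0$, because its Laplace transform is analytic on $|\operatorname{Re}t|<1$ and so vanishes on the imaginary axis. I call this Laplace uniqueness.

## S.1 Proof of Lemma 1

(i) If (3) holds, then $E(\psi)=0$. For each $h$ used to define $\Lambda$, also $E(\psi h)=E\{B(X)E(h\epsilon\mid X)\}=0$. Hence $\psi\in\Lambda^\perp$.

Conversely, let $\psi\in\Lambda^\perp$. By C3, $E(|\epsilon|\mid X)>0$. For an arbitrary bounded $h(X,Y)$, define
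$$
q(X)=\frac{E(h\epsilon\mid X)}{E(|\epsilon|\mid X)},\qquad
B(X)=\frac{E(\Psi\operatorname{sign}\epsilon\mid X)}{E(|\epsilon|\mid X)} .
$$
Then $|q|\le\sup|h|$ and $E|B(X)\epsilon|\le E|\Psi|$.

The function $h_1=h-q(X)\operatorname{sign}\epsilon$ is bounded and has $E(h_1\epsilon\mid X)=0$. Thus $h_1-E(h_1)$ generates an element of $\Lambda$. Since $E(\Psi)=0$, it follows that $E(\Psi h_1)=0$. This says
$$
E(\Psi h)=E\{q(X)\Psi\operatorname{sign}\epsilon\}=E\{B(X)\epsilon h\}.
$$
As $h$ is arbitrary, (3) follows.

(ii) Use $|\phi_\sigma(w-z)|=\phi_\sigma(w-\xi)e^{\eta^2/(2\sigma^2)}$ and the Cauchy–Schwarz inequality:
$$
\left\{\int|\psi(y,w)\phi_\sigma(w-z)|\,dw\right\}^2
\le Ce^{\eta^2/\sigma^2}\int\exp\left\{-\frac{(w-\xi)^2}{\sigma^2}+\frac{\lambda w^2}{2\sigma^2}\right\}dw .
$$
The last integral is a constant times $\exp[\lambda\xi^2/\{(2-\lambda)\sigma^2\}]$. This proves (4). It also gives locally uniform absolute convergence, so $\Psi(\cdot,y)$ is entire.

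On the imaginary axis, $\Psi(\cdot,y)$ is a nonvanishing factor times a rescaled Fourier transform of the integrable function $\psi(y,w)\phi_\sigma(w)$. This proves the last claim. ∎

## S.2 Proof of Lemma 2

Suppose that (5) holds. The poles of $A/B$ are among the zeros of $B$, so Jensen's formula gives, for $r\ge1$,
$$
T(r,A/B)\le\frac1{2\pi}\int_0^{2\pi}\log\max\{|A(re^{iu})|,|B(re^{iu})|\}\,du+O(1)\le Lr^2+O(1).
$$
Hence $\kappa\le\gamma$.

Conversely, let $\kappa(F)<k<\infty$. Let $n(r)$ count the nonzero poles $p_j$ in $|z|\le r$, with multiplicity, and let $n_0$ be the order of the pole at zero. For $r\ge1$,
$$
n(r)\le2T(e^{1/2}r,F)\le2ekr^2+O(1).
$$
Thus $\sum|p_j|^{-3}<\infty$, and both
$$
B(z)=z^{n_0}\prod_j(1-z^3/p_j^3)\quad\text{and}\quad A=FB
$$
are entire. Integration by parts gives, for $|z|=r\to\infty$,
$$
\log|B(z)|\le n_0\log r+\int_0^\infty\frac{3r^3n(u)}{u(u^3+r^3)}\,du\le\frac{4\pi e}{\sqrt3}\,kr^2+O(\log r).
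$$
Here $n(u)$ vanishes near zero, and $\int_0^\infty u(1+u^3)^{-1}du=2\pi/3^{3/2}$.

Since $4\pi e/\sqrt3<19.8$, it follows that
$$
T(r,A)\le T(r,F)+T(r,B)\le20.8\,kr^2+O(1).
$$
Every entire function satisfies $\log\max_{|z|=r}|A(z)|\le3T(2r,A)$ (Hayman, 1964, Chapter 1). So (5) holds with $L=250k$. Let $k$ decrease to $\kappa$. ∎

## S.3 Properties of the estimating function (9)

**Lemma S1.** The transform of (9) is $e^{-cx^2}B(x)\{y-m(x,\theta)\}$ for $x\in I$. For $|t|\le1$ and every law in the model, $E(\psi_{\theta,t}^2)$ is bounded by a constant that depends only on $c,\sigma,I,K$ and the constants in (5).

*Proof.* Let $H(z)$ be $e^{-cz^2}A(z)$ or $e^{-cz^2}B(z)$. Then
$$
|H(\xi+i\eta)|\le Ce^{L_1\xi^2+L_2\eta^2},\qquad L_1=L-c,\quad L_2=L+c,
$$
and both $|L_1|$ and $L_2$ are below $1/(2\sigma^2)$.

Put $\tilde H(w)=E\{H(w+i\sigma U')\}$, which is real by symmetry. The variable $H\{x+\sigma(U+iU')\}$ is integrable, and the law of $U+iU'$ is rotation invariant. The mean value property therefore gives $E\{\tilde H(x+\sigma U)\}=H(x)$. This proves the first claim.

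By Cauchy's theorem, for every real $\xi$,
$$
\tilde H(w)=(2\pi\sigma^2)^{-1/2}\int H(\xi+i\eta)\exp\left\{\frac{(\xi+i\eta-w)^2}{2\sigma^2}\right\}d\eta .
$$
Indeed, $\xi=w$ gives the definition, and the integrand has Gaussian decay in $\eta$ on vertical strips. Taking $\xi=w/(1+2\sigma^2L_1)$ yields
$$
|\tilde H(w)|\le Ce^{aw^2},\qquad a=\frac{L_1}{1+2\sigma^2L_1}.
$$
Hence $|\psi_{\theta,t}(y,w)|\le C(1+|y|)e^{aw^2+C|w|}$.

If $c>L$, then $a<0$ and $|\psi_{\theta,t}|\le C(1+|y|)$. If $c=0$, then $\sigma^2L<1/2$ gives $2a<1/(2\sigma^2)$. In that case $E(e^{2aW^2+C|W|}\mid X=x)$ is bounded on the bounded interval $I$. In both cases the claim follows from $E(Y^2)<K$ and the independence of $U$ from $(X,Y)$. ∎

## S.4 Proof of the Main Theorem

*Step 1: a nonzero element of $\Lambda^\perp$ forces $\sigma^2\gamma\le1/2$.*

Choose $R$ with $G_0([-R,R])>0$. By C3,
$$
p(y,w)\ge c_y\exp\{-(|w|+R)^2/(2\sigma^2)\}
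$$
for some $c_y>0$. Thus, for $\psi\in\Lambda^\perp$ and $\nu$-almost every $y$, Lemma 1(ii) applies with every $\lambda\in(1,2)$.

The measures $Q_0$ and $G_0\otimes\nu$ have the same null sets. By Lemma 1(i) and Fubini's theorem, for $\nu$-almost every $y$, identity (3) holds for $G_0$-almost every $x$. Choose $y_1\ne y_2$ with both properties, and define the entire functions
$$
B_1(z)=\frac{\Psi(z,y_1)-\Psi(z,y_2)}{y_1-y_2},\qquad A_1(z)=y_1B_1(z)-\Psi(z,y_1).
$$
Then $B_1=B$ and $A_1=m_0B_1$ hold $G_0$-almost everywhere. By continuity, the second identity holds throughout $I$.

If $B_1\equiv0$, then for almost every $y$ the function $\Psi(\cdot,y)$ vanishes on $I$, and hence on $\mathbb C$. Lemma 1(ii) then gives $\psi=0$.

If $B_1\not\equiv0$, then (4) gives (5) with $L=\lambda/\{2\sigma^2(2-\lambda)\}$. Letting $\lambda$ decrease to $1$ proves $\sigma^2\gamma\le1/2$.

*Step 2: $\Lambda^\perp=\{0\}$ implies (6).*

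Fix a unit vector $v$ and $\varepsilon>0$. Since $v^{\rm T}S_\theta\in\Lambda$, there is an $h$ as in Section 3.2 with
$$
\|v^{\rm T}S_\theta-E(h\mid Y,W)\|_2\le\varepsilon .
$$
Put $t=3MN^{-1/2}$. Let $P_1$ and $P_2$ be the observed laws under $Q_{\theta_0+tv}$ and $(1+th)\,dQ_0$. Both belong to $\mathcal U_\delta$ for large $N$.

Differentiability in quadratic mean passes to a measurable function of the data, and the new score is the conditional expectation of the old one (van der Vaart, 1998, Section 25.5). Therefore
$$
\|dP_1^{1/2}-dP_2^{1/2}\|_2\le t\varepsilon/2+o(t).
$$
The total variation distance between the $N$-fold products is then at most $3M\varepsilon/2+o(1)$.

The two parameters are $3MN^{-1/2}$ apart, so no estimate is within $MN^{-1/2}$ of both. The two error probabilities thus sum to at least $1-3M\varepsilon/2-o(1)$. Since $\varepsilon$ is arbitrary, (6) follows. Steps 1 and 2 prove (a).

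*Step 3: proof of (b).*

Choose a representation (5) of $m_0$ with $L$ below the relevant bound, and form (9). Write $B_0(x)=e^{-cx^2}B(x)$. By Lemmas S1 and 1(i), each $\psi_{\theta_0,t}$ lies in $\Lambda^\perp$. By C3,
$$
E(\psi_{\theta_0,t}\,v^{\rm T}S_{\rm eff})=E\{e^{tX}B_0(X)\,\epsilon\,v^{\rm T}\dot\ell\}=E\{e^{tX}B_0(X)\,v^{\rm T}\dot m_0(X)\}.
$$
The function $e^{|x|}B_0(x)\dot m_0(x)$ is bounded on $I$, by C1 and the choice of $c$.

If $v^{\rm T}S_{\rm eff}=0$, Laplace uniqueness gives $B_0(X)v^{\rm T}\dot m_0(X)=0$ almost surely. The zeros of $B_0$ are isolated and $G_0$ has no atoms. Hence $v=0$ by C2. ∎

## S.5 Proof of Theorem 1

Consider a member of $\mathcal U_\delta$ with parameter $\theta'$ and covariate law $G$. By (7),
$$
\mu_\theta(t):=E(\psi_{\theta,t})=\int e^{tx}B_\theta(x)\{m(x,\theta')-m(x,\theta)\}\,dG(x).
$$
Norms of functions of $t$ are taken in $L^2[-1,1]$. I claim that, for small $\delta$ and some $c_1>0$,
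$$
c_1\|\theta-\theta'\|\le\|\mu_\theta\|\le C\|\theta-\theta'\|, \tag{S.1}
$$
uniformly over $\theta\in\Theta$ and $\mathcal U_\delta$. The upper bound follows from E2 and the convexity of $\Theta$.

Suppose that the lower bound fails. Then there are $\theta'_j\to\theta_0$, laws $G_j$ with $dG_j/dG_0\to1$ uniformly, and $\theta_j\ne\theta'_j$, for which $\|\mu_{\theta_j}\|/\|\theta_j-\theta'_j\|\to0$. Pass to a subsequence along which $\theta_j$ and the direction of $\theta_j'-\theta_j$ converge. By E1 and Montel's theorem, one may also assume that $B_{\theta_j}$ converges locally uniformly to an entire $B_\infty\not\equiv0$.

The quotients
$$
\frac{m(x,\theta'_j)-m(x,\theta_j)}{\|\theta'_j-\theta_j\|}
$$
converge pointwise to a function $u(x)$. If $\theta_j\to\theta_0$, then $u=v^{\rm T}\dot m_0$ for a unit vector $v$. Otherwise $u$ is a nonzero multiple of $m_0-m(\cdot,\theta_\infty)$, with $\theta_\infty\ne\theta_0$. In both cases C2 shows that $u(X)$ is not almost surely zero.

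By E2 and dominated convergence, $\int e^{tx}B_\infty u\,dG_0=0$ for almost all $|t|\le1$. Laplace uniqueness gives $B_\infty(X)u(X)=0$ almost surely. This is impossible, because $B_\infty$ has isolated zeros and $G_0$ has no atoms. So (S.1) holds.

By E3, each block average differs from $\mu_\theta$ by an error whose expected squared norm is at most $C/N$. Put $b=c_1MN^{-1/2}/2$.

For small $\delta$ and large $N$, some grid point $\theta^\circ$ lies within $(d/N)^{1/2}$ of $\theta'$. Then $E\{D_j(\theta^\circ)^2\}\le C/N$, and
$$
\operatorname{pr}\{\operatorname{median}_jD_j(\theta^\circ)>b\}\le C/M^2 . \tag{S.2}
$$

Now take a grid point $\theta$ with $R_\theta=N^{1/2}\|\theta-\theta'\|>M$. By (S.1), the event $D_j(\theta)\le b$ requires an error of norm at least $c_1R_\theta N^{-1/2}/2$. Its probability is thus at most $C/R_\theta^2$. The median is at most $b$ only if this happens in $d+1$ independent blocks, which has probability at most $CR_\theta^{-2d-2}$.

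The sum of these bounds over the grid points with $R_\theta>M$ is at most $CM^{-d-2}$. Outside these events and the event in (S.2), the minimizer has $R_{\hat\theta}\le M$. ∎

## S.6 Proofs of Theorem 2 and Corollary 1

For Theorem 2, Lemma S1 gives (7) with $B_\theta(z)=e^{-cz^2}B(z)$, and it gives E3. The common bound in (5) and the normalization at $x_0$ give E1. Condition E2 follows from C1, since either $I$ is bounded or $|B_\theta(x)|\le Ce^{-(c-L)x^2}$. Theorem 1 now applies. ∎

For Corollary 1, an affine change of variable in (5) shows that $\gamma(m_0)=\beta_0^2\gamma(F)$. By part (a) of the Main Theorem, root-N estimation fails for large $\sigma$ if $\gamma(F)>0$, and for every $\sigma$ if $\gamma(F)=\infty$.

Suppose that $\gamma(F)<L_0<\infty$, and take a representation (5) of $F$ with constant $L_0$. Since $F$ is continuous, each real zero of $B$ is a zero of $A$ of at least the same order. After dividing both by a polynomial, $B$ has no zero on the compact set of intercepts in $\Theta$. The pairs
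$$
A(\alpha+\beta z)/B(\alpha),\qquad B(\alpha+\beta z)/B(\alpha)
$$
then give the representations required in Theorem 2, with $x_0=0$ and any $L>L_0\max_\Theta\beta^2$. So root-N estimation is possible for small $\sigma$, and for every $\sigma$ if $\gamma(F)=0$. Lemma 2 converts these statements into (i) and (ii). ∎

## S.7 Proof of Theorem 3

Rescale and reflect $X$ so that $\sigma=1$ and $\beta_0=s^{1/2}$. Condition C3 holds for the Bernoulli family. Its root density is smooth in $\theta$, and its conditional Fisher information is continuous in $\theta$ and uniformly bounded in $x$ near $\theta_0$ (van der Vaart, 1998, Lemma 7.6). Define
$$
\lambda_*=\frac{s+\rho}{s+\rho+1},\qquad c_*=\frac{\lambda_*}{2-\lambda_*}=\frac{s+\rho}{s+\rho+2},
$$
with $\lambda_*=c_*=1$ if $\rho=\infty$. For finite $\rho$, the sign of $s-1-c_*$ is that of $s^2+\rho s-2\rho-2$. In all cases it is therefore the sign of $s-s^*(\rho)$.

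**Proof of (a).** First, for $y\in\{0,1\}$ and every $\lambda\in(\lambda_*,2)$, there is $c_\lambda>0$ with
$$
p(y,w)\ge c_\lambda e^{-\lambda w^2/2}. \tag{S.3}
$$
For bounded $I$ this was shown in S.4. Otherwise,
$$
f(y\mid x)g(x)\ge\exp\{-(s+\rho)x^2/2+o(x^2)\}.
$$
Integrating against $\phi_1(w-x)$ over $|x-w/(1+s+\rho)|\le1$ gives $p(y,w)\ge\exp\{-\lambda_*w^2/2+o(w^2)\}$. Since $p$ is positive and continuous, (S.3) follows.

Let $\psi\in\Lambda^\perp$ and $B(z)=\Psi(z,1)-\Psi(z,0)$. By (3) and the identity theorem,
$$
\Psi(z,0)=-B(z)\Phi(\alpha_0+\beta_0z),\qquad z\in\mathbb C .
$$
Integration by parts in
$$
\Phi(\alpha_0+iu)=\Phi(\alpha_0)+i\int_0^u\phi_1(\alpha_0+ir)\,dr
$$
shows that $|\Phi(\alpha_0+i\beta_0\eta)|=\exp\{s\eta^2/2+o(\eta^2)\}$ as $|\eta|\to\infty$. Combining this with (4) and (S.3) gives $|B(z)|\le Ce^{C|z|^2}$ and
$$
|B(\xi)|\le e^{c_*\xi^2/2+o(\xi^2)},\qquad |B(i\eta)|\le e^{-(s-1)\eta^2/2+o(\eta^2)} .
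$$

Since $s>s^*(\rho)$, one can choose $c_*<c<s-1$. The function $H(z)=B(z)e^{-cz^2/2}$ then satisfies $|H(z)|\le Ce^{-a|z|^2}$ on both coordinate axes, for some $a>0$.

The remaining argument is in the spirit of Hardy (1933). Write the even function $H(z)H(-z)$ as $J(z^2)$. Then $J$ is entire of exponential type, and $|J(u)|\le Ce^{-2a|u|}$ for real $u$. By the Paley–Wiener theorem, the Fourier transform of $J$ has compact support. By the exponential decay, that transform is analytic in a strip around $\mathbb R$. Hence $J\equiv0$ and $B\equiv0$.

Both transforms $\Psi(\cdot,y)$ therefore vanish, and Lemma 1(ii) gives $\psi=0$. Step 2 of S.4 now yields (6).

**Proof of (b).** Choose
$$
\max(0,s-1)<c<\min(s,c_*),\qquad \omega=\frac1{1+c}.
$$
The inequalities $c>s-1$, $c<s$ and $c<c_*$ give, respectively,
$$
s\omega<1,\qquad \frac{s\omega^2}{1-s\omega}>1-\omega,\qquad 2(1-\omega)<\lambda_* . \tag{S.4}
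$$
Choose $s'\in(c,s)$ and a finite $u\ge0$, with $u=0$ if $\rho=0$ and $u<\rho$ otherwise, such that
$$
\lambda:=\frac{s'+u}{s'+u+1}>2(1-\omega).
$$
Then $\int e^{ux^2/2}dG_0<\infty$. Replace $\Theta$ by a small closed ball around $\theta_0$. Choose it so that $\beta^2>s'$ throughout, and so that the first two inequalities of (S.4) hold with $\beta^2$ in place of $s$.

*Condition E1.* Completing the square gives
$$
\omega^{1/2}e^{(1-\omega)w^2/2}\phi_1(w-x)=e^{cx^2/2}\,\phi_{\omega^{-1/2}}(w-x/\omega).
$$
Under the normal density on the right, $\alpha+\beta\omega w$ has mean $\alpha+\beta x$ and variance $\beta^2\omega$. The probit term in (10) thus has mean $\Phi(\alpha+\beta x)$. So (7) holds with $B_\theta(x)=e^{cx^2/2}$.

*Condition E2.* On the ball, $\|\dot m(x,\theta)\|\le Ce^{-s'x^2/2}$, and $s'>c$.

*Condition E3.* Suppose first that $y=1$ and $w\ge0$, or that $y=0$ and $w\le0$. The normal tail bound gives
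$$
|\psi_{\theta,t}(y,w)|\le C\exp\left\{\left(1-\omega-\frac{\beta^2\omega^2}{1-\beta^2\omega}\right)\frac{w^2}2+C|w|\right\},
$$
which is bounded by (S.4) and the choice of the ball.

On the other two half-lines, $\psi_{\theta,t}^2\le Ce^{(1-\omega)w^2+C|w|}$. Consider $y=1$ and $w<0$, under any law in $\mathcal U_\delta$ with $\delta$ small. Covariate values $x\ge0$ contribute at most $\phi_1(w)$ to the density of $(Y,W)$. For $x<0$, the success probability is at most $Ce^{-s'x^2/2}$, so these values contribute at most
$$
C\sup_x\left\{\phi_1(w-x)e^{-(s'+u)x^2/2}\right\}\int e^{ux^2/2}\,dG(x)\le Ce^{-\lambda w^2/2}.
$$
The density is therefore at most $Ce^{-\lambda w^2/2}$. The case $y=0$, $w>0$ is symmetric. Since $\lambda>2(1-\omega)$, E3 follows.

Theorem 1 now gives (2). Step 3 of S.4, with $B_0(x)=e^{cx^2/2}$, shows that the information is nonsingular.

Finally, the argument with $\rho=0$ and $u=0$ uses nothing about the tails of $G_0$. It therefore applies to every covariate law in C2 whenever $s<\sqrt2$. ∎
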